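\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assum}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wstar}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\dv}{div}
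\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Vortex filaments by variational convergence]{Vortex filament dynamics for the Gross--Pitaevskii and complex Ginzburg--Landau equations by variational convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the vortex filament conjecture for the Gross--Pitaevskii equation: for well-prepared data, the vorticity follows the binormal curvature flow of an arbitrary closed filament for as long as this flow is smooth and embedded. The result holds in every dimension $n\ge3$, for inhomogeneous condensates, and for every mixture of Hamiltonian and dissipative dynamics. The equation is turned into a scalar energy inequality by means of a representative function, in the sense of Fitzpatrick, of a noncyclic monotone operator. The limit is then identified through an explicit calibration.
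\end{abstract}

\maketitle

\section{\bf Introduction}

We study the limit as $\eps\to0$ of the equations
\begin{equation}\label{eq:intro}
\big(\delta_\eps-i\beta_\eps|\log\eps|\big)\,\dot u_\eps=\Delta u_\eps+\frac1{\eps^2}\big(1-|u_\eps|^2\big)u_\eps\qquad\text{in }(0,T)\times\Omega .
\end{equation}
The unknown is complex valued, $\Omega\subset\R^n$ is open, $n\geq3$, and the parameters $\delta_\eps\ge0$, $\beta_\eps\in\R$ tend to limits $\delta,\beta$ with $\delta^2+\beta^2=1$. Suppose that the initial vorticity concentrates on a smooth closed submanifold $\Sigma_0$ of codimension two, with the least possible energy at leading order. We will show that at later times it concentrates on the solution $\Sigma_t$ of
\begin{equation}\label{eq:law-intro}
(\delta-\beta R)\,v_\Sigma=H\qquad\text{on }\Sigma_t ,
\end{equation}
where $v_\Sigma$ is the normal velocity, $H$ the mean curvature vector, and $R$ the rotation by a right angle in the normal plane.

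The main case is $(\delta_\eps,\beta_\eps)=(0,1)$. Then \eqref{eq:intro} is the time-rescaled Gross--Pitaevskii equation, the basic model for superfluids and Bose--Einstein condensates. For $n=3$ the law \eqref{eq:law-intro} becomes the \emph{binormal curvature flow}
\begin{equation}\label{eq:binormal}
\partial_t\gamma=\partial_s\gamma\times\partial_s^2\gamma
\end{equation}
of a curve parameterized by arclength. Such laws were derived by formal asymptotics by {\sc Pismen \& Rubinstein} \cite{PR} and {\sc E} \cite{E}. The assertion that they describe the limit of the Gross--Pitaevskii dynamics is the \emph{vortex filament conjecture} for this equation.

The conjecture is discussed in all dimensions by {\sc Jerrard} \cite{J02}, who proved it when $\Sigma_0$ is a round sphere of multiplicity one and obtained partial results for general data. Further special geometries have been treated since. Traveling rings and helices were constructed by {\sc Bethuel, Orlandi, \& Smets} \cite{BOS04} and {\sc Chiron} \cite{Chiron}. Leapfrogging rings and nearly parallel filaments were analyzed by {\sc Jerrard \& Smets} \cite{JS18,JS21}, and filaments of small curvature by {\sc Zhang} \cite{Zhang}. To our knowledge, the case of a closed filament of arbitrary shape has remained open.

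The \emph{parabolic} case $\beta_\eps=0$ is well understood. Convergence to the mean curvature flow is due to {\sc Jerrard \& Soner} \cite{JSo99} and {\sc Lin} \cite{Lin} in the smooth regime, and to {\sc Bethuel, Orlandi, \& Smets} \cite{BOS06} beyond singularities, see also \cite{AS}. For \emph{mixed} dynamics, $\delta\beta\ne0$, the results we know of concern point vortices in the plane \cite{KMMS,Miot}. The planar Hamiltonian problem is solved in \cite{CJ,LX} and, for inhomogeneous condensates, in \cite{JS15b}.

The work closest to ours is that of {\sc Jerrard \& Smets} \cite{JS15} on the limit equation \eqref{eq:binormal}. They extend the tangent vector of a smooth solution to a vector field on $\R^3$, use this field to measure the distance from a generalized solution, and prove weak-strong uniqueness by the Gronwall Lemma. Relative energies of this kind also govern the sharp interface limit of the Allen--Cahn equation, see {\sc Fischer, Laux, \& Simon} \cite{FLS}. For \eqref{eq:intro} there is an additional obstacle. An elliptic distortion of size $s$ of the cross-section of a vortex costs an energy of order $s^2$, but changes the stress by an amount of order $s$. Hence a direct use of the field of \cite{JS15} bounds the growth of the relative energy only by its square root, and this does not prevent it from leaving zero.

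\medskip
\paragraph{\bf Our result}
Theorem \ref{thm:main} establishes the convergence of \eqref{eq:intro} to \eqref{eq:law-intro} on every interval on which the latter has a smooth embedded solution. No symmetry or smallness is required, filaments may be knotted or linked, and a nonconstant background density is allowed. The conjecture in $\R^3$ is Corollary \ref{cor:GP}. We do not address the evolution after a self-intersection, nor rates of convergence.

We write the energy inequality in the variational form used by {\sc Roche, Rossi, \& Stefanelli} \cite{RRS}. They pass to the limit in inclusions $\alpha_k(\dot u)+\partial\cE(u)\ni0$, with $\alpha_k$ monotone but not cyclically monotone and $\cE$ nonconvex. The inclusion is first written as a scalar energy balance, by means of a convex function which represents $\alpha_k$ in the sense of {\sc Fitzpatrick} \cite{Fitz}. Then the lower limit is taken along affine minorants of this function. Finally, a chain rule inequality identifies the limit. Equation \eqref{eq:intro} has exactly this form, with the noncyclic operator $\alpha_\eps=\delta_\eps-i\beta_\eps|\log\eps|$ and the Ginzburg--Landau energy $\cE_\eps$. Accordingly, we start from
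\begin{equation}\label{eq:fitz}
\cE_\eps(u_\eps(t))+\int_0^t f_\eps\big(\dot u_\eps,-\partial\cE_\eps(u_\eps)\big)\dd s\le\cE_\eps(u_\eps(0)),
\end{equation}
where $f_\eps$ represents $\alpha_\eps$. For $\beta_\eps=0$ this is the starting point of {\sc Sandier \& Serfaty} \cite{SS04b}.

The theorems of \cite{RRS} do not apply as they stand. Our energies are singularly perturbed, the operators $\alpha_\eps$ diverge, and no chain rule is available for the limit objects. We use only the minorants of $f_\eps$ generated by inner variations of $u_\eps$, and obtain lower semicontinuity from the product estimate of \cite{SS04}. The limit is identified through a pointwise inequality between Hermitian matrices, for a calibration of the smooth flow. This calibration is the main new ingredient. It differs from the field of \cite{JS15} by a term which is quadratic in the second fundamental form, and which cancels the first-order effect of elliptic distortions (Remark \ref{rmk:G}).

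\medskip
\noindent{\bf Structure of the paper.}
Section \ref{s:fitz} introduces the representative function. In Section \ref{s:setup} we recall the facts on Jacobians that we need, list the assumptions, and reformulate the equation. The main theorem, its consequences, and some examples are in Section \ref{s:main}. The theorem is proved in Section \ref{s:proof}, using the calibration constructed in Appendix \ref{s:app}.

\section{\bf Representative functions}\label{s:fitz}

Let $\cX$ be a real Hilbert space. A convex and lower semicontinuous $f:\cX\times\cX\to(-\infty,\infty]$ \emph{represents} an operator $\alpha$ on $\cX$ if
\[
f(a,a^*)\ge\la a^*,a\ra\quad\text{for all }a,a^*\in\cX,\qquad\text{with equality iff }a^*\in\alpha(a).
\]
Every maximal monotone operator has a representative \cite{Fitz}. We use the self-dual one which {\sc Ghoussoub} \cite{Gh} associates with the sum of a subdifferential and a skew-adjoint operator, see also \cite[Sec.~2]{RRS}.

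\begin{lemma}\label{l:repr}
Let $\cX$ be a complex Hilbert space, regarded as a real one, and let $\delta\ge0$, $\mu\in\R$. Then the operator $\alpha(a)=(\delta-i\mu)a$ is represented by
\begin{equation}\label{eq:repr}
f(a,a^*)=\frac\delta2\|a\|^2+\sup_{b\in\cX}\Big\{\la a^*+i\mu a,b\ra-\frac\delta2\|b\|^2\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
The function $f$ is a supremum of continuous convex functions. Since $\la ia,a\ra=0$, the choice $b=a$ gives $f(a,a^*)\ge\la a^*,a\ra$. Equality holds iff $b=a$ maximizes the concave function in braces, that is, iff $a^*+i\mu a=\delta a$.
\end{proof}

The operator $\alpha$ is cyclically monotone only for $\mu=0$. For $\delta=0$, the function $f$ is the indicator of the graph of $\alpha$. Thus \eqref{eq:fitz} carries the dynamics also when no energy is dissipated.

\section{\bf Setup and preliminary results}\label{s:setup}

\begin{notation}
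We let $\eps\in(0,1/2)$ and $\lambda_\eps=|\log\eps|$. The products $a\cdot b=\sum_j a_jb_j$, $(a\otimes b)_{jl}=a_jb_l$, and $S:Z=\sum_{j,l} S_{jl}Z_{jl}$ are bilinear, also for complex entries. We set $(Dv)_{jl}=\partial_lv_j$ and take the divergence of a matrix row by row. A Hermitian matrix has the form $S+iZ$, with $S$ real symmetric and $Z$ real antisymmetric. We write $S+iZ\ge0$ if $\bar z\cdot(S+iZ)z\ge0$ for all complex vectors $z$.
\end{notation}

\subsection{Submanifolds and Jacobians}
By a \emph{filament} we mean a smooth compact embedded submanifold $\Sigma\subset\Omega$ of dimension $n-2$, without boundary, possibly disconnected, and with oriented normal bundle. Given a local, positively oriented, orthonormal frame $\nu_1,\nu_2$ of the normal bundle, we set
\[
N=\nu_1\otimes\nu_1+\nu_2\otimes\nu_2,\quad P=I-N,\quad R=\nu_2\otimes\nu_1-\nu_1\otimes\nu_2,\quad\zeta=\nu_1+i\nu_2 .
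\]
The matrices $N,P,R$ do not depend on the frame, and $\zeta$ is determined up to a phase. We have
\begin{equation}\label{eq:zeta}
\zeta\otimes\bar\zeta=N+iR,\qquad iR\zeta=\zeta,\qquad iR\bar\zeta=-\bar\zeta,\qquad RP=0,\qquad R:R=2 .
\end{equation}
The shape operator of a normal field $\eta$ acts on tangent vectors by $L_\eta w=-P\partial_w\eta$. The mean curvature is the normal vector $H$ defined by $H\cdot\eta=\tr L_\eta$.

For $O\subset\R^m$ open and $w\in H^1_{\rm loc}(O;\C)$ we define the symmetric and the antisymmetric matrix
\begin{equation}\label{eq:AJ}
A_\eps(w)=\frac1{\pi\lambda_\eps}\re\big(\nabla w\otimes\nabla\bar w\big),\qquad J(w)=\frac1\pi\im\big(\nabla w\otimes\nabla\bar w\big).
\end{equation}
The second one is the \emph{Jacobian}, or vorticity, of $w$. It satisfies
\begin{equation}\label{eq:exact}
2\pi J_{jl}(w)=\partial_j\im(w\,\partial_l\bar w)-\partial_l\im(w\,\partial_j\bar w).
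\end{equation}
In the next statement, compactness and (a) are due to {\sc Jerrard \& Soner} \cite{JSo02} and {\sc Alberti, Baldo, \& Orlandi} \cite{ABO}, and (b) is the product estimate of {\sc Sandier \& Serfaty} \cite[Thm.~1]{SS04}. The local version given here follows from the one in bounded smooth domains by exhaustion.

\begin{theorem}[Compactness and product estimate]\label{thm:SS}
Let $m\geq3$, $\eps_k\to0$, and let $w_k\in H^1_{\rm loc}(O;\C)$ satisfy
\begin{equation}\label{eq:bound}
\sup_k\frac1{\lambda_{\eps_k}}\int_{K}\Big(|\nabla w_k|^2+\frac{(1-|w_k|^2)^2}{\eps_k^2}\Big)<\infty\qquad\text{for all compact }K\subset O .
\end{equation}
Then, along a subsequence, $J(w_k)\to J$ in $\cD'(O)$ for a matrix-valued Radon measure $J$, and
\begin{itemize}
\item[(a)] the Hodge dual of $\sum_{j<l}J_{jl}\,\mathrm{d}x_j\wedge\mathrm{d}x_l$ is an integer-multiplicity rectifiable $(m-2)$-current without boundary in $O$;
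\item[(b)] for all $X,Y\in C_c(O;\R^m)$,
\[
\Big|\int X\cdot JY\Big|\le\liminf_{k\to\infty}\Big(\int X\cdot A_{\eps_k}(w_k)X\Big)^{1/2}\Big(\int Y\cdot A_{\eps_k}(w_k)Y\Big)^{1/2}.
\]
\end{itemize}
\end{theorem}

Because of the factor $\lambda_\eps$ in \eqref{eq:AJ}, the matrix $A_\eps+iJ$ is in general not nonnegative. We use (b) in the following form, which says that it becomes nonnegative in the limit.

\begin{lemma}\label{l:pos}
Let $\eps_k\to0$ and let $(w_k)$ satisfy \eqref{eq:bound}. Let $S+iZ\ge0$ on $O$, with $S$ continuous and $Z$ smooth and compactly supported, and let $Z_k\to Z$ in $\cD(O)$. Then
\[
\liminf_{k\to\infty}\int_O\big(S:A_{\eps_k}(w_k)+Z_k:J(w_k)\big)\ge0 .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence which realizes the lower limit and to which Theorem \ref{thm:SS} applies. By the Banach--Steinhaus Theorem, $\int Z_k:J(w_k)\to\int Z:J$.

Let $\chi\in C_c(O;[0,1])$ be equal to $1$ on the support of $Z$. Then $\chi S+iZ=\chi(S+iZ)\ge0$ and $(1-\chi)S\ge0$. Since $A_{\eps_k}(w_k)\geq0$, we may thus suppose that $S$ has compact support. The columns $X_l+iY_l$ of $(S+iZ)^{1/2}$ are then continuous and compactly supported, and
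\[
S=\sum_l\big(X_l\otimes X_l+Y_l\otimes Y_l\big),\qquad Z=\sum_l\big(Y_l\otimes X_l-X_l\otimes Y_l\big).
\]
By (b) and the inequality $2ab\le a^2+b^2$,
\[
\liminf_{k\to\infty}\int S:A_{\eps_k}(w_k)\ge2\sum_l\Big|\int X_l\cdot JY_l\Big|\ge-\int Z:J .\qedhere
\]
\end{proof}

\subsection{Basic assumptions}
We fix a positive function $\rho\in C^\infty(\Omega)$, the background density, and write $\dv_\rho X=\rho^{-1}\dv(\rho X)$. The equation we treat is
\begin{equation}\label{eq:pde}
(\delta_\eps-i\beta_\eps\lambda_\eps)\,\dot u+\partial\cE_\eps(u)=0,\qquad\partial\cE_\eps(u):=-\dv_\rho\nabla u-\frac\rho{\eps^2}(1-|u|^2)u .
\end{equation}
It reduces to \eqref{eq:intro} for $\rho\equiv1$. The expression $\partial\cE_\eps$ is the formal gradient of the energy with respect to the scalar product of $\cX=L^2(\Omega,\rho\dd x;\C)$, where
\[
\cE_\eps(u)=\frac1{\pi\lambda_\eps}\int_\Omega\rho\Big(\frac{|\nabla u|^2}2+\frac{\rho(1-|u|^2)^2}{4\eps^2}\Big),\qquad\la a,b\ra_\eps=\frac1{\pi\lambda_\eps}\int_\Omega\rho\,\re(a\bar b).
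\]
We let $f_\eps$ be the function \eqref{eq:repr} for this scalar product and the parameters $\delta_\eps$ and $\mu=\beta_\eps\lambda_\eps$.

\begin{assum}[Operators]\label{ass:op}
We have $\delta_\eps\ge0$ and $(\delta_\eps,\beta_\eps)\to(\delta,\beta)$ as $\eps\to0$, with $\delta^2+\beta^2=1$.
\end{assum}

\begin{assum}[Limit flow]\label{ass:flow}
The filaments $\Sigma_t\subset\Omega$, $t\in[0,T]$, are the images of a fixed manifold under a smooth family of embeddings, and are oriented continuously in $t$. Their normal velocity is
\begin{equation}\label{eq:law}
v_\Sigma=(\delta+\beta R)H_\rho,\qquad H_\rho:=H-N\nabla\log\rho .
\end{equation}
\end{assum}

Any limit $(\delta,\beta)\neq(0,0)$ can be normalized as above by rescaling time. Relation \eqref{eq:law} is equivalent to $(\delta-\beta R)v_\Sigma=H_\rho$. We denote by $\sigma_t$ the restriction of the Hausdorff measure $\mathcal H^{n-2}$ to $\Sigma_t$.

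\begin{definition}[Solution]\label{def:sol}
A \emph{solution} of \eqref{eq:pde} is a function
\[
u\in C([0,T];H^1_{\rm loc}(\Omega;\C))\cap L^2(0,T;H^2_{\rm loc}(\Omega;\C))\quad\text{with}\quad\dot u\in L^2(0,T;\cX)
\]
which satisfies \eqref{eq:pde} almost everywhere, together with
\begin{equation}\label{eq:energy}
\cE_\eps(u(t))+\delta_\eps\int_0^t\|\dot u\|_\eps^2\dd s\le\cE_\eps(u(0))<\infty\qquad\text{for all }t\in[0,T].
\end{equation}
\end{definition}

Boundary conditions enter only through \eqref{eq:energy}. Solutions of lower regularity are considered in Section \ref{ss:further}. Given a solution $u_\eps$, we let $A_\eps(t)$ and $J_\eps(t)$ be the $n\times n$ matrices \eqref{eq:AJ} of $u_\eps(t)$, and we set
\[
p_\eps=\frac{\rho(1-|u_\eps|^2)^2}{4\pi\lambda_\eps\eps^2},\qquad e_\eps=\frac12\tr A_\eps+p_\eps,\qquad q_\eps=\frac{|\dot u_\eps|^2}{\pi\lambda_\eps},\qquad V_\eps=\frac1\pi\im(\dot u_\eps\nabla\bar u_\eps).
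\]
Thus $\cE_\eps(u_\eps)=\int\rho\,e_\eps$. If time is taken as the coordinate of index $0$, then $q_\eps$ is the $(0,0)$ entry of the space-time matrix $A_\eps(u_\eps)$, and $V_\eps$ collects the $(0,l)$ entries of $J(u_\eps)$.

\begin{proposition}[Variational reformulation]\label{p:var}
Let $u_\eps$ be a solution of \eqref{eq:pde} and $t\in[0,T]$. Then \eqref{eq:fitz} holds, and for every $v\in C_c^\infty([0,T]\times\Omega;\R^n)$
\begin{equation}\label{eq:var}
\cE_\eps(u_\eps(t))+\int_0^t\!\!\int_\Omega\rho\Big(\frac{\delta_\eps}2q_\eps-\frac{\delta_\eps}2v\cdot A_\eps v+\beta_\eps v\cdot V_\eps+\cT_\eps[v]\Big)\le\cE_\eps(u_\eps(0)),
\end{equation}
where
\[
\cT_\eps[v]=Dv:A_\eps-\tfrac12(\dv_\rho v)\tr A_\eps-(\dv v+2v\cdot\nabla\log\rho)\,p_\eps .
\]
Moreover, for every antisymmetric $\omega\in C_c^\infty([0,T]\times\Omega;\R^{n\times n})$,
\begin{equation}\label{eq:kin}
\Big[\frac12\int_\Omega\rho\,\omega:J_\eps\Big]_0^t=\int_0^t\!\!\int_\Omega\rho\Big(\frac12\partial_t\omega:J_\eps+\dv_\rho\omega\cdot V_\eps\Big).
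\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:pde} and Lemma \ref{l:repr}, $f_\eps(\dot u_\eps,-\partial\cE_\eps(u_\eps))=\delta_\eps\|\dot u_\eps\|^2_\eps$ for almost all times. Hence \eqref{eq:energy} gives \eqref{eq:fitz}. We bound $f_\eps$ from below by choosing $b=-v\cdot\nabla u_\eps$ in \eqref{eq:repr}. For this choice,
\[
\|b\|_\eps^2=\int\rho\,v\cdot A_\eps v,\qquad\la i\beta_\eps\lambda_\eps\dot u_\eps,b\ra_\eps=\beta_\eps\int\rho\,v\cdot V_\eps .
\]
For almost all times we have $u_\eps\in H^2_{\rm loc}$ and, by the equation, $(1-|u_\eps|^2)u_\eps\in L^2_{\rm loc}$. Therefore $\tr A_\eps$ and $p_\eps$ belong to $W^{1,1}_{\rm loc}$, and two integrations by parts give
\[
\la-\partial\cE_\eps(u_\eps),b\ra_\eps=\int\Big(\rho\,Dv:A_\eps+\frac\rho2\,v\cdot\nabla\tr A_\eps+\rho^2v\cdot\nabla\frac{p_\eps}\rho\Big)=\int\rho\,\cT_\eps[v].
\]
This proves \eqref{eq:var}.

For any smooth function in place of $u_\eps$, formula \eqref{eq:exact} in space-time yields $\partial_tJ_{jl}=\partial_jV_l-\partial_lV_j$. Multiplying by $\rho\,\omega_{jl}/2$ and integrating by parts, we get \eqref{eq:kin}. The identity extends to $u_\eps$ by approximation in $H^1(0,T;L^2_{\rm loc})\cap L^2(0,T;H^2_{\rm loc})$, a space which embeds into $C([0,T];H^1_{\rm loc})$.
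\end{proof}

\subsection{A substitute for the chain rule}
For small $r\in(0,1]$, the closed $2r$-neighborhood of $\Sigma_t$ is contained in $\Omega$ for all $t$, and on it the nearest-point projection $\Pi(t,\cdot)$ onto $\Sigma_t$ is well defined and smooth in $(t,x)$. We extend $\nu_a$, $\zeta$, $N$, $P$, $R$, and $H_\rho$ to this neighborhood by composition with $\Pi$, and we set
\[
d(t,x)=\min\{\dist(x,\Sigma_t),r\}.
\]

\begin{proposition}[Calibration]\label{p:cal}
Let $\delta\geq 0$, $\delta^2+\beta^2=1$, and let Assumption \emph{\ref{ass:flow}} hold. For $r$ small enough there exist $C_0>0$, a smooth function $\varphi$, and smooth vector fields $v,g$ on $[0,T]\times\Omega$, all vanishing where $d=r$, with the following properties. Setting
\[
\omega=\varphi R,\qquad B=Dv+Dv^\top-(\dv_\rho v)I-\delta(v\otimes v+g\otimes g),
\]
we have on $[0,T]\times\Omega$
\begin{align}
&0\le\varphi\le1-d^2,\qquad\varphi(t,\cdot)=1\ \text{ on }\Sigma_t,\label{C1}\\
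&\beta v+\dv_\rho\omega=\delta g,\label{C2}\\
&B+i\partial_t\omega+C_0(I-i\omega)\ge0.\label{C3}
\end{align}
\end{proposition}

The proof is in Appendix \ref{s:app}. By \eqref{eq:zeta} and \eqref{C1},
\begin{equation}\label{eq:kernel}
(1-d^2)I-i\omega\ge0,\qquad\ker(I-i\omega)=\begin{cases}\C\zeta&\text{on }\Sigma_t,\\ \{0\}&\text{elsewhere.}\end{cases}
\end{equation}
In particular, we may enlarge $C_0$ so that also
\begin{equation}\label{C4}
|\dv v+2v\cdot\nabla\log\rho|\le C_0 .
\end{equation}
From now on $\omega,v,g,C_0$ are fixed. The \emph{relative energy} of a solution $u_\eps$ is
\[
\cF_\eps(t)=\cE_\eps(u_\eps(t))-\frac12\int_\Omega\rho\,\omega(t):J_\eps(t).
\]

\section{\bf Main results}\label{s:main}

Here and below, $o(1)$ stands for a quantity which vanishes as $\eps\to0$, uniformly in $t\in[0,T]$.

\begin{theorem}\label{thm:main}
Let Assumptions \emph{\ref{ass:op}} and \emph{\ref{ass:flow}} hold, and let $u_\eps$ be solutions of \eqref{eq:pde} with $\sup_\eps\cE_\eps(u_\eps(0))<\infty$.
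\begin{enumerate}
\item \emph{(Stability)} For all $t\in[0,T]$,
\begin{equation}\label{eq:stab}
\int_\Omega\rho\,d^2e_\eps(t)-o(1)\le\cF_\eps(t)\le\mathrm{e}^{C_0t}\cF_\eps(0)+o(1).
\end{equation}
\item \emph{(Convergence)} Let $\theta$ assign a positive integer, independent of time, to each connected component of the filament. Suppose that the data are \emph{well prepared}, namely
\begin{equation}\label{eq:wp}
J_\eps(0)\to\theta R\,\sigma_0\ \text{ in }\cD'(\Omega),\qquad\cE_\eps(u_\eps(0))\to\int\theta\rho\dd\sigma_0 .
\end{equation}
Then, whenever $t_\eps\to t$ in $[0,T]$,
\begin{equation}\label{eq:conv}
J_\eps(t_\eps)\to\theta R\,\sigma_t\ \text{ in }\cD'(\Omega),\qquad\cE_\eps(u_\eps(t_\eps))\to\int\theta\rho\dd\sigma_t ,
\end{equation}
and $A_\eps(t_\eps)\wstar\theta N\sigma_t$, $e_\eps(t_\eps)\wstar\theta\sigma_t$ as Radon measures on $\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
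Condition \eqref{eq:wp} says that the data form a recovery sequence in the sense of $\Gamma$-convergence \cite{ABO}. It prescribes no vortex profile, and it allows any excess of order $o(|\log\eps|)$ in the unnormalized energy. For a knot or link in $\R^3$ and $\theta=1$ one can take $u_\eps(0)=w/\max\{|w|,\eps\}$. Here $w$ is smooth, equals $1$ outside a ball, vanishes only on $\Sigma_0$, and coincides near $\Sigma_0$ with $(x-\Pi)\cdot\zeta$ for a Seifert framing.
\end{remark}

\subsection{Further results}\label{ss:further}
We now specialize to the Gross--Pitaevskii equation, with $\rho\equiv1$.

\medskip
\paragraph{\bf The three-dimensional case.}
Consider
\begin{equation}\label{eq:GP}
i\partial_t\psi+\Delta\psi+\eps^{-2}(1-|\psi|^2)\psi=0\qquad\text{in }\R\times\R^3
\end{equation}
in the energy space $\mathbb E=\{\psi\in H^1_{\rm loc}:\nabla\psi\in L^2,\ 1-|\psi|^2\in L^2\}$. We recall the following facts from {\sc G\'erard} \cite{Ge}. The space $\mathbb E$ carries a complete metric which controls $\|\nabla\psi-\nabla\tilde\psi\|_{L^2}+\||\psi|^2-|\tilde\psi|^2\|_{L^2}$, and for which $\psi+w\to\psi$ as $w\to0$ in $H^1$. For each datum in $\mathbb E$, equation \eqref{eq:GP} has a unique solution in $C(\R;\mathbb E)$. This solution conserves the energy and depends continuously on the datum, locally uniformly in time. If $\Delta\psi(0)\in L^2$, then $\Delta\psi\in C(\R;L^2)$.

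\begin{corollary}[Vortex filament conjecture]\label{cor:GP}
Let $\Sigma_t$, $t\in[0,T]$, be a finite union of disjoint embedded closed curves which evolve smoothly by \eqref{eq:binormal}, and let $\tau$ be the unit tangent. Let $\psi_\eps\in C(\R;\mathbb E)$ solve \eqref{eq:GP}, and set $u_\eps(t)=\psi_\eps(t/|\log\eps|)$. If
\[
\nabla\re u_\eps(t)\times\nabla\im u_\eps(t)\to\pi\tau\sigma_t\ \text{ in }\cD'(\R^3),\qquad\cE_\eps(u_\eps(t))\to\mathcal H^1(\Sigma_t)
\]
hold for $t=0$, then they hold for all $t\in[0,T]$, and $e_\eps(t)\wstar\sigma_t$.
\end{corollary}

\begin{proof}
Orient the normal planes by $Rw=\tau\times w$. Then \eqref{eq:binormal} is \eqref{eq:law} with $(\delta,\beta)=(0,1)$. Moreover, $\pi J(u)w=(\nabla\re u\times\nabla\im u)\times w$ for all $w\in\R^3$.

Assume first that $\Delta\psi_\eps(0)\in L^2$. The function $(1-|u_\eps|^2)u_\eps$ is bounded in $L^2$ uniformly in time, because $1-|u_\eps|^2$ is bounded in $L^2$ and $(|u_\eps|-1)^+$ is bounded in $H^1\subset L^6$. Hence $u_\eps$ is a solution in the sense of Definition \ref{def:sol}, and Theorem \ref{thm:main} applies.

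In general, the mollifications of $\psi_\eps(0)$ have Laplacian in $L^2$ and converge to $\psi_\eps(0)$ in $\mathbb E$. For each $\eps$ we can thus choose one of them so that the densities $J_\eps(t)$ and $e_\eps(t)$ of the two solutions differ by at most $\eps$ in $L^1(\R^3)$, for all $t\in[0,T]$. This reduces the claim to the first case.
\end{proof}

\paragraph{\bf Weak solutions in higher dimension.}
For large $n$ the Gross--Pitaevskii equation is energy-supercritical, and solutions as regular as in Definition \ref{def:sol} may not be available. Since Theorem \ref{thm:main} allows $\delta_\eps\to0$ at any speed, it also covers the weak solutions obtained by vanishing damping.

\begin{corollary}\label{cor:weak}
Let Assumption \emph{\ref{ass:flow}} hold with $(\delta,\beta)=(0,1)$, and let the data $u_\eps(0)$ satisfy \eqref{eq:wp}. Suppose that for each $\eps$ there are solutions $u_\eps^j$ of \eqref{eq:pde} with datum $u_\eps(0)$ and parameters $(\delta^j_\eps,1)$, such that $\delta^j_\eps\to0$ and $u_\eps^j(t)\rightharpoonup u_\eps(t)$ in $H^1_{\rm loc}$ for every $t$, as $j\to\infty$. Then $J(u_\eps(t))\to\theta R\sigma_t$ in $\cD'(\Omega)$ for all $t\in[0,T]$.
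\end{corollary}

\begin{proof}
Fix $t$ and a test field $Z$. By \eqref{eq:exact} and the Rellich Theorem, $J(u^j_\eps(t))\to J(u_\eps(t))$ in $\cD'(\Omega)$. Choose $j=j(\eps)$ such that $\delta_\eps^j\le\eps$ and $|\int Z:(J(u_\eps^j(t))-J(u_\eps(t)))|\le\eps$, and apply Theorem \ref{thm:main} to $u_\eps^{j(\eps)}$.
\end{proof}

\subsection{Examples}
Let $n=3$. For $\rho\equiv1$ and $\delta\beta\ne0$, the theorem derives from the complex Ginzburg--Landau equation the law
\[
v_\Sigma=\delta H+\beta\,\tau\times H
\]
of local induction with friction. For $\beta_\eps=0$ it gives back the known convergence to the smooth mean curvature flow.

For general $\rho$ and $(\delta_\eps,\beta_\eps)=(0,1)$, the function $\psi=\sqrt\rho\,u_\eps$ solves the Gross--Pitaevskii equation with an external potential,
\[
i\lambda_\eps\dot\psi+\Delta\psi+\Big(\frac{\rho-|\psi|^2}{\eps^2}-\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big)\psi=0 .
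\]
The limit law is $v_\Sigma=\tau\times(H-\nabla\log\rho)$. This is the leading-order motion of a bent vortex in a nonrotating trap, obtained formally in \cite{SF}.

\section{\bf Proof of Theorem \ref{thm:main}}\label{s:proof}

\paragraph{\bf Outline.}
We insert the calibration into \eqref{eq:var} and \eqref{eq:kin}. Condition \eqref{C2} and Lemma \ref{l:pos} in space-time remove all terms containing $\dot u_\eps$. Condition \eqref{C3} and Lemma \ref{l:pos} at fixed time bound the remaining terms by the relative energy. Once the latter is known to vanish, \eqref{eq:kernel} identifies the limit.

\begin{notation}
We denote by $C$ constants independent of $\eps$ and $t$, and by $K\subset\Omega$ a compact set containing the $r$-neighborhoods of all the $\Sigma_t$. To prove a uniform bound $Y_\eps(t)\ge-o(1)$, it suffices to show that $\liminf_kY_{\eps_k}(t_k)\ge0$ whenever $\eps_k\to0$ and $t_k\to t$.
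\end{notation}

\noindent\textbf{Step 1 - A priori estimates and the relative energy balance:}
By \eqref{eq:energy},
\begin{equation}\label{eq:apriori}
\sup_{t\in[0,T]}\int_\Omega\rho\,e_\eps(t)+\delta_\eps\int_0^T\!\!\int_\Omega\rho\,q_\eps\le C .
\end{equation}
As $\rho$ is locally bounded away from zero, every sequence $u_{\eps_k}(t_k)$ satisfies \eqref{eq:bound} on $\Omega$.

Set $v_\eps=v$ if $\delta>0$. If $\delta=0$, then $\beta=\pm1$ and we set $v_\eps=(\beta/\beta_\eps)v$ for small $\eps$. In both cases $v_\eps\to v$ in $C^1$, with supports in $[0,T]\times K$. We write \eqref{eq:var} for $v_\eps$ and subtract \eqref{eq:kin}. This gives
\[
\cF_\eps(t)+Y_\eps(t)+\int_0^t\!\!\int_\Omega\rho\Big(\cT_\eps[v_\eps]-\frac{\delta_\eps}2v_\eps\cdot A_\eps v_\eps-\frac\delta2g\cdot A_\eps g+\frac12\partial_t\omega:J_\eps\Big)\le\cF_\eps(0),
\]
where
\[
Y_\eps(t)=\int_0^t\!\!\int_\Omega\rho\Big(\frac{\delta_\eps}2q_\eps+(\beta_\eps v_\eps+\dv_\rho\omega)\cdot V_\eps+\frac\delta2g\cdot A_\eps g\Big).
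\]
By \eqref{eq:apriori}, replacing $(\delta_\eps,v_\eps)$ with $(\delta,v)$ outside $Y_\eps$ produces an error $o(1)$. Recalling the definition of $B$ and \eqref{C4}, we obtain
\begin{equation}\label{eq:balance}
\cF_\eps(t)+Y_\eps(t)\le\cF_\eps(0)-\frac12\int_0^t\!\!\int_\Omega\rho\big(B:A_\eps+\partial_t\omega:J_\eps\big)+C_0\int_0^t\!\!\int_\Omega\rho\,p_\eps+o(1).
\end{equation}

\medskip
\noindent\textbf{Step 2 - Lower limit of the rate terms:}
We claim that
\begin{equation}\label{eq:Y}
Y_\eps(t)\ge-o(1).
\end{equation}
If $\delta=0$, then $\beta_\eps v_\eps+\dv_\rho\omega=0$ by \eqref{C2}, so that $Y_\eps\ge0$. No bound on $\dot u_\eps$ is needed in this case.

Let $\delta>0$, $\eps_k\to0$, and $t_k\to t$. On $O=(-1,T+1)\times\Omega$ consider the stopped functions
\[
w_k(s,x)=u_{\eps_k}\big(\min\{s^+,t_k\},x\big).
\]
By \eqref{eq:apriori} they satisfy \eqref{eq:bound} in dimension $m=n+1$. Their time derivative vanishes for $s\notin[0,t_k]$. We extend $v$ and $g$ smoothly to all times, with spatial support in $K$, and regard them as vectors of $\R^{1+n}$ orthogonal to the time direction $\mathbf e_0$.

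Fix $\kappa\in(0,1)$. Take $\eta\in C_c^\infty((-\kappa,t+\kappa);[0,1])$ equal to $1$ near $[0,t]$, and $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $K$. Define
\[
S+iZ=\frac\delta2\,\eta\rho\,(\chi\mathbf e_0-ig)\otimes(\chi\mathbf e_0+ig)\ge0,\qquad Z_k=\frac12\eta\rho\,(\mathbf e_0\otimes g_k-g_k\otimes\mathbf e_0),
\]
with $g_k=\delta g+(\beta_{\eps_k}-\beta)v$. Then $Z_k\to Z$ in $\cD(O)$, and by \eqref{C2} we have $g_k=\beta_{\eps_k}v+\dv_\rho\omega$ on $[0,T]\times\Omega$. For times outside $[0,t_k]$, the only contribution to the integral below comes from the term $g\otimes g$ in $S$. Hence \eqref{eq:apriori} gives, for large $k$,
\[
\int_O\big(S:A_{\eps_k}(w_k)+Z_k:J(w_k)\big)\le Y_{\eps_k}(t_k)+C\big(|\delta_{\eps_k}-\delta|+\kappa+|t_k-t|\big),
\]
with $C$ independent of $\kappa$. Lemma \ref{l:pos} yields $\liminf_kY_{\eps_k}(t_k)\ge-C\kappa$. As $\kappa$ is arbitrary, \eqref{eq:Y} follows.

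\medskip
\noindent\textbf{Step 3 - The stability estimate:}
Let $\eps_k\to0$ and $t_k\to t$. By \eqref{C3}, the matrix
\[
S(t)+iZ(t)=\rho\big(B(t)+C_0I\big)+i\rho\big(\partial_t\omega(t)-C_0\omega(t)\big)
\]
is nonnegative. We have $Z(t_k)\to Z(t)$ in $\cD(\Omega)$, while $S(t_k)-S(t)$ is supported in $K$ and tends to zero uniformly. Lemma \ref{l:pos}, applied to $u_{\eps_k}(t_k)$, therefore shows that, uniformly in time,
\begin{equation}\label{eq:slice}
-\frac12\int_\Omega\rho\big(B:A_\eps+\partial_t\omega:J_\eps\big)\le\frac{C_0}2\int_\Omega\rho\big(\tr A_\eps-\omega:J_\eps\big)+o(1).
\end{equation}
Combining \eqref{eq:balance}, \eqref{eq:Y}, and \eqref{eq:slice}, we find
\[
\cF_\eps(t)\le\cF_\eps(0)+o(1)+C_0\int_0^t\cF_\eps(s)\dd s .
\]
For fixed $\eps$ the function $\cF_\eps$ is bounded and lower semicontinuous. The Gronwall Lemma gives the second inequality in \eqref{eq:stab}. As for the first one, note that
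\[
\cF_\eps-\int_\Omega\rho\,d^2e_\eps\ge\frac12\int_\Omega\rho\big((1-d^2)\tr A_\eps-\omega:J_\eps\big),
\]
and apply the same argument to the matrix $\rho((1-d^2)I-i\omega)$, which is nonnegative by \eqref{eq:kernel}. This proves part (1).

\medskip
\noindent\textbf{Step 4 - Structure of the limit points:}
Assume now \eqref{eq:wp}. Since $\omega:R=2$ on $\Sigma_0$, we have $\cF_\eps(0)\to0$. By part (1),
\begin{equation}\label{eq:Fzero}
\sup_{t\in[0,T]}|\cF_\eps(t)|\to0 .
\end{equation}
Let $\eps_k\to0$ and $t_k\to t$. Along a subsequence, $J_{\eps_k}(t_k)\to J$ as in Theorem \ref{thm:SS}, and $A_{\eps_k}(t_k)\wstar A$, $p_{\eps_k}(t_k)\wstar p\geq0$ as Radon measures.

Apply Lemma \ref{l:pos} to $S+iZ=\chi\,z\otimes\bar z$, with $z\in\C^n$ and $0\le\chi\in C_c^\infty(\Omega)$. It shows that $\bar z\cdot(A+iJ)z$ is a nonnegative measure for every $z$. Consequently $A+iJ=M\mu$, where $\mu=\frac12\tr A$ and the density $M$ is a nonnegative Hermitian matrix of trace $2$. By lower semicontinuity and \eqref{eq:Fzero},
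\[
\frac12\int\rho\,\tr\big((I-i\omega(t))M\big)\dd\mu+\int\rho\dd p=\int\rho\Big(\frac12\tr A-\frac12\omega(t):J+p\Big)\le\lim_{k\to\infty}\cF_{\eps_k}(t_k)=0 .
\]
Both terms on the left are nonnegative. Hence $p=0$, and the range of $M$ lies in the kernel of $I-i\omega(t)$ for $\mu$-almost all points. In view of \eqref{eq:kernel}, the measure $\mu$ is concentrated on $\Sigma_t$ and $M=\zeta\otimes\bar\zeta$. By \eqref{eq:zeta}, this means that $A=N\mu$ and $J=R\mu$.

The current in Theorem \ref{thm:SS}(a) is thus supported in $\Sigma_t$. By the Constancy Theorem \cite[4.1.31]{Fe}, it is an integer multiple of each connected component of $\Sigma_t$. We conclude that
\begin{equation}\label{eq:struct}
J=\vartheta R\sigma_t,\qquad A=\vartheta N\sigma_t,\qquad p=0,
\end{equation}
for some locally constant function $\vartheta:\Sigma_t\to\Z$.

\medskip
\noindent\textbf{Step 5 - Identification of the multiplicity and conclusion:}
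Fix a component $\Sigma'_t$ of the moving filament. Let $\omega'$ be equal to $\omega$ where $\Pi(t,x)\in\Sigma'_t$, and to zero elsewhere. This is a smooth field. The function
\[
\vartheta_\eps(t)=\Big(2\int_{\Sigma_t'}\rho\dd\sigma_t\Big)^{-1}\int_\Omega\rho\,\omega'(t):J_\eps(t)
\]
is continuous on $[0,T]$, because $u_\eps\in C([0,T];H^1_{\rm loc})$. In the situation of Step 4, $\vartheta_{\eps_k}(t_k)$ converges to the value of $\vartheta$ on $\Sigma'_t$. Hence $\sup_t\dist(\vartheta_\eps(t),\Z)\to0$.

By continuity, for small $\eps$ the integer closest to $\vartheta_\eps(t)$ does not depend on $t$. By \eqref{eq:wp}, it is the value of $\theta$ on $\Sigma_0'$. Therefore $\vartheta=\theta$ in \eqref{eq:struct}. The limits do not depend on the subsequence, which proves the convergence of $J_\eps$, $A_\eps$, and $e_\eps$. Finally,
\[
\cE_\eps(u_\eps(t_\eps))=\cF_\eps(t_\eps)+\frac12\int_\Omega\rho\,\omega(t_\eps):J_\eps(t_\eps)\to\int\theta\rho\dd\sigma_t .
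\]
This completes the proof of part (2). \qed

\appendix
\section{\bf Construction of the calibration}\label{s:app}

We prove Proposition \ref{p:cal}. Let $y=x-\Pi(t,x)$. All computations take place in the tube $\{|y|\le r\}$, where $d=|y|$, and the symbols $O(d)$, $O(d^2)$ are uniform in $(t,x)$. A vector field $X$ on the tube is called \emph{normal} if $NX=X$ everywhere.

\subsection{Calculus in the tube}
We have $D\Pi=(I-L_y)^{-1}P$, the inverse being taken on the tangent space. The extended frame therefore satisfies
\begin{equation}\label{eq:frame}
(D\nu_a)N=0,\qquad\dv\nu_a=-\tr\big(L_{\nu_a}(I-L_y)^{-1}\big),\qquad a=1,2 .
\end{equation}
Define the normal field $h=-\sum_a(\dv_\rho\nu_a)\nu_a$. For a normal vector $\eta$ we have
\[
h\cdot\eta=\tr\big(L_\eta(I-L_y)^{-1}\big)-\eta\cdot\nabla\log\rho(x).
\]
Thus $h$ does not depend on the frame, and expanding in $y$ we get
\begin{equation}\label{eq:h}
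h=H_\rho+Gy+O(d^2).
\end{equation}
Here $G=NGN$ is the \emph{symmetric} matrix, depending only on $(t,\Pi(t,x))$, given by
\[
\eta\cdot G\eta'=\tr(L_\eta L_{\eta'})-\eta\cdot D^2\log\rho(\Pi)\,\eta'\qquad\text{for normal }\eta,\eta' .
\]
From the first relation in \eqref{eq:frame} we deduce the exact identities
\begin{equation}\label{eq:div}
\dv_\rho R=(\dv_\rho\nu_1)\nu_2-(\dv_\rho\nu_2)\nu_1=-Rh,\qquad\dv_\rho X=N:DX-h\cdot X\quad\text{for normal }X .
\end{equation}
The second one follows by writing $X=\sum_aX_a\nu_a$, so that $N:DX=\sum_a\nu_a\cdot\nabla X_a$.

\subsection{The fields}
Choose $\Lambda$ so large that $\eta\cdot(\Lambda-G)\eta\ge2|\eta|^2$ for all normal vectors $\eta$. Then take $r$ so small that $y\cdot(\Lambda-G)y\le2$ in the tube. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$. We set
\begin{equation}\label{eq:fields}
\begin{gathered}
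\varphi=\chi(|y|)\Big(1-\frac\Lambda2|y|^2+\frac12y\cdot Gy\Big),\qquad\omega=\varphi R,\\
\xi=\varphi h-N\nabla\varphi,\qquad v=(\delta+\beta R)\xi,\qquad g=-Rv=(\beta-\delta R)\xi ,
\end{gathered}
\end{equation}
and extend these fields by zero. They are smooth, and $\xi,v,g$ are normal.

Property \eqref{C1} is clear. By \eqref{eq:div}, $\dv_\rho\omega=R\nabla\varphi-\varphi Rh=-R\xi$. Hence
\[
\beta v+\dv_\rho\omega=\beta\delta\xi-(1-\beta^2)R\xi=\delta g,
\]
which is \eqref{C2}.

The normal vectors $v$ and $g$ are orthogonal and have length $|\xi|$. It follows that
\begin{equation}\label{eq:B}
\xi\cdot v=\delta|\xi|^2,\qquad B=Dv+Dv^\top-(\dv_\rho v)I-(\xi\cdot v)N .
\end{equation}
Near the filament $N\nabla\varphi=(G-\Lambda)y$. Together with \eqref{eq:h}, this gives the decisive cancellation of $G$:
\begin{equation}\label{eq:xi}
\xi=H_\rho+\Lambda y+O(d^2).
\end{equation}
In particular, by \eqref{eq:law},
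\begin{equation}\label{eq:onSigma}
\xi=h,\qquad v=v_\Sigma,\qquad(Dv)N=\Lambda(\delta N+\beta R)\qquad\text{on }\Sigma_t .
\end{equation}
The flow of $v$ therefore carries $\Sigma_0$ onto $\Sigma_t$.

\subsection{The matrix inequality}
It remains to prove \eqref{C3}. Consider the Hermitian matrix $Q=B+i\partial_t\omega$.

\begin{lemma}\label{l:Q}
We have $|Q\zeta|=O(d)$ and $\bar\zeta\cdot Q\zeta=O(d^2)$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to show that $Q\zeta=0$ on $\Sigma_t$. There, \eqref{eq:onSigma}, \eqref{eq:zeta}, and \eqref{eq:div} give
\[
(Dv)\zeta=\Lambda(\delta-i\beta)\zeta,\qquad N(Dv)^\top\zeta=\Lambda(\delta+i\beta)\zeta,\qquad\dv_\rho v=2\Lambda\delta-\xi\cdot v .
\]
Inserting these into \eqref{eq:B}, we obtain
\begin{equation}\label{eq:Bzeta}
B\zeta=P(Dv)^\top\zeta\qquad\text{on }\Sigma_t .
\end{equation}
On $\Sigma_t$ we also have $\varphi=1$ and $\partial_t\varphi=0$, so that $\partial_t\omega=\partial_tR$. Differentiating $iR\zeta=\zeta$ in time yields $i(\partial_tR)\zeta=(I-iR)\partial_t\zeta$. Since the frame is orthonormal, $N\partial_t\zeta$ is a multiple of $\zeta$. Hence
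\begin{equation}\label{eq:Rzeta}
i(\partial_t\omega)\zeta=P\partial_t\zeta\qquad\text{on }\Sigma_t .
\end{equation}
Now follow a point of the filament along the flow of $v$, and transport a tangent vector by $\dot w=(Dv)w$. It stays tangent, so $w\cdot\zeta=0$ at all times. As $(D\zeta)v=0$ by \eqref{eq:frame}, differentiation gives $w\cdot((Dv)^\top\zeta+\partial_t\zeta)=0$. Thus \eqref{eq:Bzeta} and \eqref{eq:Rzeta} add up to zero.

For the second assertion we compute in the whole tube. By \eqref{eq:zeta},
\[
\bar\zeta\cdot Q\zeta=N:B+R:\partial_t\omega .
\]
Relations \eqref{eq:B} and \eqref{eq:div} give $N:B=2(h-\xi)\cdot v$, and $R:R=2$ gives $R:\partial_t\omega=2\partial_t\varphi$. Since $h-\xi=(1-\varphi)h+N\nabla\varphi$ and $v$ is normal,
\[
\tfrac12\,\bar\zeta\cdot Q\zeta=(1-\varphi)\,h\cdot v+(\partial_t+v\cdot\nabla)\varphi .
\]
Near the filament, $1-\varphi$ is a quadratic form in $y$ with smooth coefficients. The first term is therefore $O(d^2)$. Moreover, $(\partial_t+v\cdot\nabla)y$ vanishes on $\Sigma_t$, because the flow of $v$ preserves the set $\{y=0\}$. So this derivative is $O(d)$, and the second term is $O(d^2)$ as well.
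\end{proof}

\begin{proof}[Proof of \eqref{C3}]
Outside the tube $Q=0$ and $\omega=0$. In the tube, write $z\in\C^n$ as $z=c\zeta+z'$ with $\bar\zeta\cdot z'=0$. By \eqref{eq:zeta}, the Hermitian matrix $iR$ is the identity on $\C\zeta$ and is nonpositive on its orthogonal complement. Hence \eqref{C1} gives
\[
\bar z\cdot(I-i\omega)z\ge2(1-\varphi)|c|^2+|z'|^2\ge2d^2|c|^2+|z'|^2 .
\]
On the other hand, by Lemma \ref{l:Q},
\[
|\bar z\cdot Qz|\le C\big(d^2|c|^2+d|c||z'|+|z'|^2\big)\le2C\big(d^2|c|^2+|z'|^2\big).
\]
Thus \eqref{C3} holds with $C_0=2C$.
\end{proof}

\begin{remark}[The role of the matrix $G$]\label{rmk:G}
For a curve in $\R^3$ and $\rho\equiv1$ we have $G=H\otimes H$. Near the curve, $\omega$ is then the vector product with
\[
\Big(1-\frac\Lambda2|y|^2+\frac12(H\cdot y)^2\Big)\tau .
\]
The field of \cite{JS15} is $\tau$ times a function of $|y|$ alone. If the term $y\cdot Gy$ is dropped from \eqref{eq:fields}, the above computation gives $\zeta\cdot Q\zeta=2(\delta+i\beta)\,\zeta\cdot G\zeta$ on $\Sigma_t$. This is nonzero wherever the curve is bent, and \eqref{C3} then fails for every $C_0$. The entry $\zeta\cdot Q\zeta$ couples $\zeta$ with $\bar\zeta$, and the gradients $\zeta+s\bar\zeta$ are precisely those of the elliptically distorted vortices described in the Introduction.
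\end{remark}

\end{document}
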